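\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Large self-similar solutions to NLS]{On large forward self-similar solutions to the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and $4/n\le\alpha<4/(n-1)$. We prove that the equation $i\partial_tu+\Delta u=\pm|u|^\alpha u$ in $\R^n$ has a global forward self-similar solution for every datum that is homogeneous of degree $-2/\alpha$ and square integrable on the unit sphere. No restriction is placed on the size or symmetry of the datum, or on the sign of the nonlinearity. This includes the focusing and defocusing mass-critical equations. We also treat the defocusing cubic equation in $\R^3$ for all homogeneous data that are smooth away from the origin. For these equations we thereby remove the smallness assumption from the existence theorem of Cazenave and Weissler. The proof carries over a cancellation found by Gui, Liu and Xie for the two-dimensional Navier-Stokes equations, with radiation taking the place of viscous dissipation. We combine it with a monotonicity formula and an $\epsilon$-regularity estimate for the far field of the profile.
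\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u=\lambda|u|^\alpha u\quad\text{in }\R^n\times(0,\infty),\qquad u(x,0)=\varphi(x).
\end{equation}
The unknown $u$ is complex valued, $n\ge2$, $\alpha>0$, and $\lambda=1$ (defocusing) or $\lambda=-1$ (focusing). The equation is preserved by the scaling $u(x,t)\mapsto\ell^{2/\alpha}u(\ell x,\ell^2t)$, $\ell>0$. The solutions fixed by all these maps are called self-similar. They and their data have the form
\begin{equation}\label{eq:ss}
u(x,t)=t^{-1/\alpha}Q\Big(\frac{x}{\sqrt t}\Big),\qquad \varphi(x)=|x|^{-2/\alpha}a\Big(\frac{x}{|x|}\Big).
\end{equation}
Throughout we write
\[
s_c=\frac n2-\frac2\alpha,\qquad q=\alpha+2,\qquad N(u)=|u|^\alpha u .
\]
A nonzero homogeneous datum never belongs to the critical space $\dot H^{s_c}$. In the mass-critical case $\alpha=4/n$, its mass diverges logarithmically both at the origin and at infinity, so the large-data $L^2$ theory (see, e.g., \cite{Do}) does not apply. Nor is anything gained by shortening the time interval, because the problem is scale invariant.

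Cazenave and Weissler \cite{CW1} constructed self-similar solutions with $Q\in L^q$ when $\|e^{i\Delta}\varphi\|_{L^q}$ is \emph{small}, for $\alpha$ between the Strauss exponent and the energy-critical exponent. Other powers and function spaces were treated in \cite{CW2,RY,Pl,CVV}, again for small data. Large radial profiles can be studied through an ordinary differential equation. See Kavian and Weissler \cite{KW} for $\alpha=4/n$, and \cite{BMR,DS} for the special profiles that describe blow-up.

For dissipative equations there is a large-data theory. It began with the work of Jia and \v{S}ver\'ak \cite{JS} on the three-dimensional Navier-Stokes equations. In two dimensions the kinetic energy of a homogeneous datum diverges logarithmically. That case was solved by Albritton, Guillod, Korobkov and Ren \cite{AGKR} and by Gui, Liu and Xie \cite{GLX}. Further developments include \cite{GLX2,HS,ZPKC}, and \cite{Ch} for the Euler equations. To our knowledge, no corresponding result is available for \eqref{eq:NLS} with large data without symmetry, for either sign of $\lambda$.

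\subsection{Main results}
We use the following notions of solution. The second is that of \cite{CW1}.

\begin{definition}\label{def:sol}
Let $u$ and $\varphi$ be as in \eqref{eq:ss}. We call $u$ a self-similar solution with datum $\varphi$ if $Q\in C^2(\R^n)$, the equation in \eqref{eq:NLS} holds pointwise, and $u(t)\to\varphi$ in $\mathcal S'(\R^n)$ as $t\downarrow0$. It is called mild if, in addition, $Q\in L^q(\R^n)$ and
\begin{equation}\label{eq:duhamel}
u(t)=e^{it\Delta}\varphi-i\lambda\int_0^te^{i(t-t')\Delta}N(u(t'))\,dt',\qquad t>0,
\end{equation}
where the integral converges absolutely in $L^q$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $n\ge2$, $\lambda=\pm1$ and $\frac4n\le\alpha<\frac4{n-1}$, that is, $0\le s_c<\frac12$. Let $a\in L^2(S^{n-1})$, put $A=\|a\|_{L^2(S^{n-1})}$, and define $\varphi$ by \eqref{eq:ss}.
\begin{itemize}
\item[(i)] There is a self-similar solution $u$ with datum $\varphi$. For all $r\ge1$ its profile satisfies
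\begin{equation}\label{eq:mainbounds}
\int_{B_r}\big(|\nabla Q|^2+|y|^2|Q|^2\big)\,dy\le C(A)r^{2+2s_c},\qquad \int_{B_r}|Q|^q\,dy\le C(A)r^{2s_c}.
\end{equation}
\item[(ii)] If $\alpha=4/n$, this solution is mild and $\|Q\|_{L^q}\le C(A)$.
\item[(iii)] If $\alpha>4/n$ and $e^{i\Delta}\varphi\in L^q$, which holds in particular for smooth $a$, this solution is mild and
\[
\|Q\|_{L^q}\le2\|e^{i\Delta}\varphi\|_{L^q}+C(A),\qquad \|u(t)-e^{it\Delta}\varphi\|_{L^2}\le C\|Q\|_{L^q}^{\alpha+1}t^{s_c/2}.
\]
\end{itemize}
\end{theorem}

Theorem \ref{thm:main} covers the cubic equation in the plane. The cubic equation in $\R^3$ sits at the excluded endpoint $s_c=\frac12$, and we can treat it in the defocusing case.

\begin{theorem}\label{thm:cubic}
Let $n=3$, $\alpha=2$ and $\lambda=1$. For every $a\in C^\infty(S^2)$ there is a mild self-similar solution with datum $\varphi=|x|^{-1}a(x/|x|)$. It is smooth for $t>0$, and
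\[
\|u(t)\|_{L^4}\le C(a)t^{-1/8},\qquad\|u(t)-e^{it\Delta}\varphi\|_{L^2}\le C(a)t^{1/4}.
\]
\end{theorem}

\begin{remark}
In the focusing case, replace $\varphi$ by a nonzero smooth, compactly supported truncation and multiply it by a large constant. The resulting datum has negative energy, and its solution blows up in finite time \cite{Gl}. Theorem \ref{thm:main} shows that the untruncated datum has a global solution at every amplitude.
\end{remark}

\begin{remark}
We make no claim of uniqueness. We also do not cover the whole range of powers in \cite{CW1}. The powers $\alpha<4/n$ and $\alpha\ge4/(n-1)$ are left open, apart from Theorem \ref{thm:cubic}. In particular we do not treat the focusing cubic equation in $\R^3$.
\end{remark}

\subsection{Main difficulties and the key ideas}
We use degree theory, so the task is to bound all possible profiles. The equation has no dissipation and no smoothing effect on which to base such a bound. When $s_c=0$, the scaling terms of the profile equation also give no control of the $L^2$ norm.

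The latter obstruction is the one met in \cite{GLX}. There the velocity profile is written as $v_0+v_{\rm re}$, where $v_0$ is the linear part. Testing with the \emph{full} profile makes every nonlinear term cancel and leaves
\begin{equation}\label{eq:GLX}
\|\nabla v_{\rm re}\|_{L^2}^2+2\langle\nabla v_0,\nabla v_{\rm re}\rangle=0 .
\end{equation}
Thus the dissipation is controlled by the linear part. A second multiplier, adapted to the drift term, then controls the size of the profile. We follow the same two steps.

To see what replaces \eqref{eq:GLX}, let $s_c=0$ and argue formally. At infinity the profile is the sum of an incoming and an outgoing wave,
\[
Q(y)\approx|y|^{-n/2}\big(a(y/|y|)+e^{i|y|^2/4}g(y/|y|)\big).
\]
Here $a$ is given and $g$ is unknown. Write $g=g_0+g_{\rm re}$, where $g_0$ belongs to the linear solution. If we test with the full profile $\overline Q$ and take imaginary parts, the nonlinear term cancels, and we obtain
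\[
\|g_{\rm re}\|_{L^2(S^{n-1})}^2+2\Re\langle g_0,g_{\rm re}\rangle=0 .
\]
This is \eqref{eq:GLX} with radiation in place of dissipation. We use an exact version of it on every sphere, namely \eqref{eq:cancel} below. It shows that the whole local energy is controlled by the Dirichlet integral of $V=e^{-i|y|^2/4}Q$, whose growth at infinity is determined by $a$ alone. Our second multiplier is the drift term of the equation for $V$. It gives a monotonicity formula that carries the information from infinity to bounded sets. The cancellation also makes the monotone quantity coercive in the focusing case.

Two difficulties remain. For $\lambda=-1$ the monotonicity formula has an error term of the wrong sign. For both signs, the bound it gives is much too weak to control $\|Q\|_{L^q}$. Both are resolved by an $\epsilon$-regularity estimate. Near $|y|=R$ the profile solves a nonlinear Helmholtz equation with wavelength comparable to $1/R$. In units of this wavelength, the energy flux has size $R^{4s_c-2}$, which is small when $s_c<\frac12$. We show that a small flux stays small on all smaller balls, and then return to large balls with a resolvent estimate. When $s_c=\frac12$ the flux is only bounded, and Theorem \ref{thm:cubic} rests on a logarithmic gain obtained by a covering argument.

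Several tools come from stationary scattering theory, where the identity for $g_{\rm re}$ is known as the optical theorem. Our multipliers are variants of those of Morawetz and Ludwig \cite{ML} and of Perthame and Vega \cite{PV}. The resolvent bound is of Stein-Tomas type; compare \cite{KRS,KT}. Chen, Ev\'equoz and Weth \cite{CEW} used a priori bounds and topological methods to treat large incident waves for Helmholtz equations with a compactly supported defocusing nonlinearity.

Section \ref{sec:linear} introduces the profile equation and proves the linear estimates. Section \ref{sec:local} contains the $\epsilon$-regularity estimate, and Section \ref{sec:apriori} the a priori bounds. The theorems are proved in Section \ref{sec:proof}.

\section{The profile equation and the linear estimates}\label{sec:linear}

From now on $n\ge2$ and $\frac4n\le\alpha\le\frac4{n-1}$. All constants may depend on $n$ and $\alpha$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle f,g\rangle=\int f\overline g$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Set
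\[
\kappa=1-\frac2q=\frac\alpha q,\qquad\beta=1-\frac{(n+1)\kappa}2 .
\]
The assumption on $\alpha$ gives
\begin{equation}\label{eq:exponents}
1\le n\kappa<2,\qquad \beta=\kappa\Big(\frac12-s_c\Big)\ge0 .
\end{equation}
In particular, $H^1$ embeds compactly into $L^q$ on balls.

\subsection{Self-similar variables}
Let $H=-\Delta-|y|^2/16$. This operator is essentially self-adjoint on $C_c^\infty(\R^n)$. With the unitary maps $S_tf(x)=t^{-n/4}e^{i|x|^2/(8t)}f(x/\sqrt t)$, a direct computation gives the lens identity
\[
e^{i(t-t')\Delta}S_{t'}=S_t\,e^{-i\log(t/t')H}.
\]
Hence, for $\tau>0$, the kernel of $e^{-i\tau H}$ is given by Mehler's formula (see \cite{Ca})
\begin{equation}\label{eq:mehler}
\Big(8\pi i\sinh\frac\tau2\Big)^{-n/2}e^{i\phi},\qquad\phi=\frac1{16}\Big(|x-y|^2\coth\frac\tau4+|x+y|^2\tanh\frac\tau4\Big).
\end{equation}
For $\gamma\ge0$ define
\[
G_\gamma=i\int_0^\infty e^{-\gamma\tau}e^{-i\tau H}\,d\tau .
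\]
If $\gamma>0$, then $G_\gamma=(H-i\gamma)^{-1}$ on $L^2$.

Write $Q=e^{i|y|^2/8}P$. Then $u(t)=t^{s_c/2}S_tP$ and $N(u(t))=t^{s_c/2-1}S_tN(P)$. The equation in \eqref{eq:NLS} becomes
\begin{equation}\label{eq:P}
\Delta P+\frac{|y|^2}{16}P+\frac{is}2P=\lambda N(P)\quad\text{in }\R^n
\end{equation}
with $s=s_c$. By the lens identity, \eqref{eq:duhamel} is equivalent to
\begin{equation}\label{eq:fixed}
P=P_0-\lambda G_{s/2}N(P),
\end{equation}
again with $s=s_c$, where
\begin{equation}\label{eq:P0}
P_0=e^{-i|y|^2/8}e^{i\Delta}\varphi_s,\qquad\varphi_s(x)=|x|^{s-n/2}a(x/|x|).
\end{equation}
We treat $s\in[0,\frac12]$ as an independent parameter, because the mass-critical case will be reached by letting $s\downarrow0$.

The homogeneity of $\varphi_s$ gives $(H-is/2)P_0=0$. By Lemma \ref{lem:resolvent} below and density, every solution $P\in L^q$ of \eqref{eq:fixed} therefore solves \eqref{eq:P} in distributions. Since $n\kappa<2$, the usual elliptic bootstrap shows that every $L^q_{\rm loc}$ solution of \eqref{eq:P} is of class $C^2$. It is smooth if $\alpha=2$.

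\subsection{Linear estimates}
The first estimate is of a standard kind (compare \cite{CW1}), and we prove it in Appendix \ref{app}.

\begin{lemma}\label{lem:linear}
Let $a\in C^\infty(S^{n-1})$ and $0\le s\le\frac12$. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $B_1$ and $\chi=1$ outside $B_2$. Then
\[
|e^{i\Delta}\varphi_s(y)-\chi(y)\varphi_s(y)|\le C(a,s)\langle y\rangle^{-n/2-s}.
\]
In particular $|P_0|\le C(a,s)\langle y\rangle^{s-n/2}$, and $P_0\in L^q$ if $s<n\kappa/2$.
\end{lemma}

Let $\one_R$ denote multiplication by the characteristic function of $\{|y|\ge R\}$.

\begin{lemma}[Resolvent estimates]\label{lem:resolvent}
The operators $G_\gamma:L^{q'}\to L^q$, $\gamma\ge0$, are compact, uniformly bounded, and norm continuous in $\gamma$. For $R\ge2$,
\begin{equation}\label{eq:res1}
\|\one_RG_\gamma\|_{q'\to q}+\|G_\gamma\one_R\|_{q'\to q}\le C(1+\gamma)^{-\beta}R^{-\kappa}\log R .
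\end{equation}
If $\gamma>0$ and $F\in L^{q'}$, then $G_\gamma F\in L^2$ and
\begin{equation}\label{eq:res2}
\gamma\|G_\gamma F\|_2^2=\Im\langle G_\gamma F,F\rangle .
\end{equation}
Moreover, for $\gamma>0$,
\begin{equation}\label{eq:res3}
\|\one_RG_\gamma\|_{2\to q}^2\le C\gamma^{-1}(1+\gamma)^{-\beta}R^{-\kappa}\log R .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Boundedness.} By \eqref{eq:mehler}, unitarity and interpolation,
\begin{equation}\label{eq:disp}
\|e^{-i\tau H}\|_{q'\to q}\le C\big(\sinh(\tau/2)\big)^{-n\kappa/2}.
\end{equation}
The right side is integrable on $(0,\infty)$. This gives the uniform bound and the continuity in $\gamma$.

\textbf{Step 2: Decay in $R$.} For an interval $I$ let $T_I=\int_Ie^{-\gamma\tau}e^{-i\tau H}d\tau$, with kernel $K_I$. In the variable $v=\log\tanh(\tau/4)<0$ we have $d\tau=2\sinh(\tau/2)\,dv$ and
\[
\partial_v^2\phi=\phi\ge\tfrac18e^v(|x|^2+|y|^2).
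\]
The amplitude becomes a constant times $e^{-\gamma\tau}(\sinh(\tau/2))^{1-n/2}$, which is monotone. Van der Corput's lemma \cite[Chapter VIII]{St} bounds an oscillatory integral with a monotone amplitude by $C(\inf\partial_v^2\phi)^{-1/2}$ times the supremum of the amplitude. So if $\max(|x|,|y|)\ge R$, then
\begin{align*}
|K_{[d,2d]}(x,y)|&\le Ce^{-\gamma d}d^{(1-n)/2}R^{-1},&&0<d\le\tfrac12,\\
|K_{[j,j+1]}(x,y)|&\le Ce^{-\gamma j}\min(R^{-1},e^{-j/2}),&&j\ge1 .
\end{align*}
The bound by $e^{-j/2}$ comes directly from \eqref{eq:mehler}. On $L^2$, the two operators have norms at most $de^{-\gamma d}$ and $e^{-\gamma j}$. Interpolation bounds the $L^{q'}\to L^q$ norms of $\one_RT_I$ and $T_I\one_R$ by
\[
Ce^{-\gamma d}d^\beta R^{-\kappa}\qquad\text{and}\qquad Ce^{-\gamma j}\min(R^{-1},e^{-j/2})^\kappa,
\]
respectively. The sum over $j$ is at most $Ce^{-\gamma}R^{-\kappa}\log R$. If $\beta>0$, the sum over dyadic $d$ is at most $C(1+\gamma)^{-\beta}R^{-\kappa}$. If $\beta=0$, there are $O(\log R)$ dyadic values $d\ge R^{-2}$. By \eqref{eq:disp}, the remaining values contribute at most $CR^{n\kappa-2}=CR^{-\kappa}$. This proves \eqref{eq:res1}.

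By \eqref{eq:res1} and \eqref{eq:disp}, $G_\gamma$ is a norm limit of operators $i(1-\one_R)T_I(1-\one_R)$ with compact $I\subset(0,\infty)$. These have continuous kernels on $\overline{B_R}\times\overline{B_R}$, so $G_\gamma$ is compact.

\textbf{Step 3: The $L^2$ bounds.} For $F\in L^2\cap L^{q'}$, self-adjointness of $H$ gives \eqref{eq:res2} and $\|G_\gamma^*F\|_2=\|G_\gamma F\|_2$. The general case of \eqref{eq:res2} follows by density. Applying these identities to $\one_RF$ gives $\gamma\|G_\gamma^*\one_R\|_{q'\to2}^2\le\|G_\gamma\one_R\|_{q'\to q}$, and \eqref{eq:res3} follows by duality.
\end{proof}

\section{Local estimates in the far field}\label{sec:local}

In this section $P$ is any $C^2$ solution of \eqref{eq:P}, with $\lambda=\pm1$ and $0\le s\le\frac12$. Fix $y_0$ with $R=|y_0|\ge8$, and set
\begin{equation}\label{eq:psi}
\psi(x)=R^{-2/\alpha}P\Big(y_0+\frac xR\Big),\qquad\mu(x)=\frac{|y_0+x/R|^2}{16R^2},\qquad e=|\nabla\psi|^2+\mu|\psi|^2 .
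\end{equation}
The ball $\cB=\{|x|<R^2/2\}$ corresponds to $B_{R/2}(y_0)$. In $\cB$ we have
\begin{equation}\label{eq:helm}
\Delta\psi+\Big(\mu+\frac{is}{2R^2}\Big)\psi=\lambda N(\psi),\qquad\frac1{64}\le\mu\le\frac9{64},\qquad|\nabla\mu|\le R^{-2}.
\end{equation}
Integrals over corresponding sets are related by
\begin{equation}\label{eq:dict}
\begin{aligned}
\int e\,dx&=R^{2s_c-2}\int\Big(|\nabla P|^2+\frac{|y|^2}{16}|P|^2\Big)dy,\\
\int|\psi|^q\,dx&=R^{2s_c-2}\int|P|^q\,dy .
\end{aligned}
\end{equation}
The aim of the section is the following estimate.

\begin{proposition}[$\epsilon$-regularity]\label{prop:eps}
Given $\eta,\epsilon>0$, the following holds for all $R\ge R_0(\eta,\epsilon)$. Suppose that $B_L(x_0)\subset\cB$, $L\ge8$, and
\[
\theta:=\frac1L\int_{B_L(x_0)}e\,dx\qquad\text{satisfies}\qquad L^{\frac12-s_c}\theta\le R^{-\eta}.
\]
Then
\[
\int_{B_{L/8}(x_0)}|\psi|^q\,dx\le R^\epsilon\,\theta\,\big(L^{\frac12-s_c}\theta\big)^{\alpha/2}.
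\]
\end{proposition}

\subsection{A Morrey estimate}
For $B_r(z)\subset\cB$ put
\[
E(z,r)=\int_{B_r(z)}e,\qquad U(z,r)=\int_{B_r(z)}|\psi|^q,\qquad X(z,r)=\Re\int_{\partial B_r(z)}\overline\psi\,\partial_r\psi .
\]
We omit $z$ when it is fixed, and a prime denotes $d/dr$. Note that $|X|\le4E'$. Let $b=n\kappa-1$, which lies in $[0,1)$ by \eqref{eq:exponents}, and define
\[
Z(r)=\int_{B_r(z)}\big((1-b)|\nabla\psi|^2+(1+b)\mu|\psi|^2\big).
\]
This function is nondecreasing and comparable to $E$.

Multiply \eqref{eq:helm} by $\overline\psi$, integrate over $B_r(z)$ and take real parts. This gives $\int_{B_r(z)}(|\nabla\psi|^2-\mu|\psi|^2)+\lambda U=X$, and therefore
\begin{equation}\label{eq:Z}
Z=E+\lambda bU-bX .
\end{equation}
In the same way, the multiplier $2(x-z)\cdot\nabla\overline\psi+(n-1)\overline\psi$ gives
\begin{equation}\label{eq:rellich}
E+\lambda bU=rE'-2r\int_{\partial B_r(z)}|\nabla_{\!\rm tan}\psi|^2+(n-1)X-\frac{2\lambda}qrU'+O(rR^{-2}E).
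\end{equation}
The last term collects the contributions of $\nabla\mu$ and of $is/(2R^2)$.

\begin{lemma}\label{lem:morrey}
For every $\epsilon\in(0,1)$ there are $\delta,C>0$ with the following property. If $B_L(z)\subset\cB$ and $E(z,L)\le\delta L^{1-\epsilon}$, then
\[
E(z,r)\le C(r/L)^{1-\epsilon}E(z,L)\qquad\text{for }1\le r\le L .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Decay over one step.} Fix $h\in(0,1)$ so small that
\begin{equation}\label{eq:h}
1+\log(1+h)>(1+h)^{1-\epsilon}.
\end{equation}
We claim that there is $\delta_1\in(0,\frac12)$ such that, for $r\le L$ and $r'=r/(1+h)$,
\begin{equation}\label{eq:onestep}
\frac{1+Z(r)}r+\frac r{R^2}\le\delta_1\quad\Longrightarrow\quad Z(r')\le(1+h)^{\epsilon-1}Z(r).
\end{equation}
By \eqref{eq:Z} and \eqref{eq:rellich}, at radius $\rho$ we have $E'\ge Z/\rho-C(E'/\rho+U'+R^{-2}E)$. Differentiating \eqref{eq:Z}, we deduce
\begin{equation}\label{eq:Zprime}
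Z'\ge\frac Z\rho-bX'-C\Big(\frac{E'}\rho+U'+\frac E{R^2}\Big).
\end{equation}
We use this inequality only on shells that carry little energy. Elsewhere we use $Z'\ge0$.

Let $\nu\in(0,1)$. Let $\mathcal G$ be the union of the intervals $[j,j+1]\subset[r',r]$, $j\in\mathbb N$, for which $E(j+1)-E(j)\le\nu$. Put
\[
\zeta(\rho)=\min\{1,\nu\operatorname{dist}(\rho,\R\setminus\mathcal G)\}.
\]
The Sobolev inequality holds on the shells $\{j<|x-z|<j+1\}$ with a constant independent of $j\ge1$. Also $|\zeta'|\le\nu$, and $\zeta$ vanishes outside $(r',r)$. Hence
\[
\int\zeta U'\,d\rho\le C\nu^{\alpha/2}E(r),\qquad\Big|\int\zeta X'\,d\rho\Big|=\Big|\int\zeta'X\,d\rho\Big|\le4\nu E(r).
\]
The set $[r',r]\setminus\mathcal G$ is covered by at most $2+E(r)/\nu$ unit intervals. So $\zeta=1$ on $[r',r]$ outside a set of measure at most $C\nu^{-2}(1+E(r))\le C\nu^{-2}\delta_1r$. Multiplying \eqref{eq:Zprime} by $\zeta$ and integrating, we get
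\[
Z(r)-Z(r')\ge\int\zeta Z'\,d\rho\ge\log(1+h)Z(r')-C\big(\nu+\nu^{\alpha/2}+\nu^{-2}\delta_1\big)Z(r).
\]
In view of \eqref{eq:h}, the claim follows on choosing first $\nu$ and then $\delta_1$ small.

\textbf{Step 2: Iteration.} Let $r_m=(1+h)^{-m}\delta_1L/2$. Then $r_m/R^2\le\delta_1/4$. We show by induction that, as long as $r_m\ge4/\delta_1$,
\[
Z(r_m)\le(r_m/r_0)^{1-\epsilon}Z(r_0).
\]
If this holds for $m$, then $Z(r_m)\le C(r_m/L)^{1-\epsilon}E(L)\le C\delta r_m$. For small $\delta$ we can therefore apply \eqref{eq:onestep} at $r_m$, which gives the bound for $m+1$. The lemma follows because $Z$ is nondecreasing and comparable to $E$.
\end{proof}

\subsection{Proof of the $\epsilon$-regularity estimate}

\begin{proof}[Proof of Proposition \ref{prop:eps}]
\textbf{Step 1: Small balls.} Fix $\epsilon'\in(0,1)$ with $2\epsilon'<\eta$ and $q\epsilon'<\epsilon$. Since $\theta\le R^{-\eta}$ and $L\le R^2$, Lemma \ref{lem:morrey} with exponent $\epsilon'$ applies, for large $R$, to each ball $B_{L/2}(z)$ with $|z-x_0|\le L/2$. For such $z$ it yields
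\begin{equation}\label{eq:Theta}
r^{-1}E(z,r)\le\Theta:=CR^{2\epsilon'}\theta,\qquad1\le r\le L/2 .
\end{equation}
Call $B_r(z)$ admissible if $r\ge1$ and $|z-x_0|+4r\le L/2$. Put $\Gamma=L^\beta\log R\ge1$.

\textbf{Step 2: A local resolvent inequality.} Let $B_r(z)$ be admissible. The operator $\widetilde G=(-\Delta-\mu-i/r)^{-1}$ is $R^2G_{R^2/r}$ written in the variable $x$. We rescale \eqref{eq:res1} and \eqref{eq:res3}, using $2-(n+1)\kappa=2\beta$, and obtain
\[
\|\widetilde GF\|_{L^q(\cB)}\le C\Gamma\|F\|_{q'},\qquad\|\widetilde GF\|_{L^q(\cB)}\le C(r\Gamma)^{1/2}\|F\|_2 .
\]
Take a standard cut-off $\xi\in C_c^\infty(B_{2r}(z))$ equal to one on $B_r(z)$. By \eqref{eq:helm},
\[
(-\Delta-\mu-i/r)(\xi\psi)=-\lambda\xi N(\psi)+F,\qquad\|F\|_2\le Cr^{-1}E(z,2r)^{1/2}.
\]
Together with \eqref{eq:Theta}, this gives
\begin{equation}\label{eq:localres}
\|\psi\|_{L^q(B_r(z))}\le C\Gamma\|\psi\|_{L^q(B_{2r}(z))}^{\alpha+1}+C(\Gamma\Theta)^{1/2}.
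\end{equation}

\textbf{Step 3: Induction on the radius.} We claim that, for a suitable constant $C_1$, every admissible ball satisfies
\begin{equation}\label{eq:indscale}
\|\psi\|_{L^q(B_r(z))}\le C_1(\Gamma\Theta)^{1/2}.
\end{equation}
For $r\le2$ this follows from \eqref{eq:Theta} and the Sobolev inequality. Let $r>2$ and assume the claim for radius $r/2$. The ball $B_{2r}(z)$ is covered by a bounded number of balls of radius $r/2$ with centers in $B_{2r}(z)$, and these are admissible. Hence \eqref{eq:localres} gives
\[
\|\psi\|_{L^q(B_r(z))}\le C(\Gamma\Theta)^{1/2}\Big(1+C_1^{\alpha+1}\big(\Gamma^{q/\alpha}\Theta\big)^{\alpha/2}\Big).
\]
By \eqref{eq:exponents}, $\beta q/\alpha=\frac12-s_c$. Therefore
\[
\Gamma^{q/\alpha}\Theta=C(\log R)^{q/\alpha}R^{2\epsilon'}L^{\frac12-s_c}\theta\le C(\log R)^{q/\alpha}R^{2\epsilon'-\eta}.
\]
The induction closes if $C_1\ge2C$ and $R$ is large. Finally, apply \eqref{eq:indscale} to $B_{L/8}(x_0)$. Since $(\Gamma\Theta)^{q/2}=\Theta(\Gamma^{q/\alpha}\Theta)^{\alpha/2}$ and $q\epsilon'<\epsilon$, the proposition follows.
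\end{proof}

\section{The cancellation and the a priori estimates}\label{sec:apriori}

Throughout this section $a\in C^\infty(S^{n-1})$, $\|a\|_{L^2(S^{n-1})}\le A$, $0<s\le\frac12$, and $P\in L^q$ solves \eqref{eq:fixed}. We prove the following two bounds.

\begin{theorem}\label{thm:apriori}
Let $\lambda=\pm1$. Assume either that $0<s=s_c<\frac12$, or that $s_c=0$ and $0<s\le\alpha/64$. Then for $r\ge1$,
\begin{equation}\label{eq:apriori1}
\int_{B_r}\big(|\nabla P|^2+|y|^2|P|^2\big)\le C(A)r^{2+2s},\qquad\int_{B_r}|P|^q\le C(A)r^{2s_c},
\end{equation}
and
\begin{equation}\label{eq:apriori2}
\|P\|_q\le2\|P_0\|_q+C(A).
\end{equation}
In the second case the constants do not depend on $s$.
\end{theorem}

\begin{theorem}\label{thm:apriori3}
Let $n=3$, $\alpha=2$, $\lambda=1$ and $s=\frac12$. Assume in addition that $|P_0|\le A\langle y\rangle^{-1}$. Then $\|P-P_0\|_2+\|P\|_4\le C(A)$.
\end{theorem}

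\subsection{The cancellation and the monotonicity formula}
The function $V=e^{-i|y|^2/8}P$ satisfies
\begin{equation}\label{eq:V}
\Delta V+\frac i2\Lambda V=\lambda N(V),\qquad\Lambda V=y\cdot\nabla V+\Big(\frac n2+s\Big)V .
\end{equation}
Define
\[
\cD(r)=\int_{B_r}|\nabla V|^2,\qquad\cU(r)=\int_{B_r}|V|^q,\qquad\cX(r)=\Re\int_{\partial B_r}\overline V\partial_rV,
\]
and
\[
\cF=(1+s)\cD+\lambda c_2\cU,\qquad c_1=1-\frac{n\kappa}2,\qquad c_2=s+\frac{n\kappa}2 .
\]
Both $c_1$ and $c_2$ are positive, and $c_1+c_2=1+s$.

\begin{lemma}\label{lem:identities}
For every $r>0$,
\begin{equation}\label{eq:cancel}
-\Im\int_{\partial B_r}\overline V\partial_rV=\frac r4\int_{\partial B_r}|V|^2+\frac s2\int_{B_r}|V|^2 .
\end{equation}
Furthermore,
\begin{gather}
|\cX|\le\frac4r\cD',\qquad\int_{B_r}\Big(|\nabla P|^2+\frac{|y|^2}{16}|P|^2\Big)\le5\cD,\label{eq:control}\\
\cF\ge c_1\cD+c_2\cX,\label{eq:coercive}\\
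\cF\le\frac r2\cD'+\Big(\frac n2+s\Big)\cX-\frac\lambda qr\,\cU'.\label{eq:mono}
\end{gather}
\end{lemma}

\begin{proof}
Multiply \eqref{eq:V} by $\overline V$ and integrate over $B_r$. The nonlinear term is real, and the imaginary part is \eqref{eq:cancel}. By the Cauchy-Schwarz inequality, \eqref{eq:cancel} implies
\[
r\|V\|_{L^2(\partial B_r)}\le4\|\partial_rV\|_{L^2(\partial B_r)}.
\]
This proves \eqref{eq:control}, since $|\nabla P|\le|\nabla V|+|y||V|/4$. The real part of the same identity is
\[
\cD+\lambda\cU=\cX-\frac12\int_0^r\rho\,\Im\int_{\partial B_\rho}\overline V\partial_rV\,d\rho .
\]
By \eqref{eq:cancel}, the right side is at least $\cX$. Since $\cF=c_1\cD+c_2(\cD+\lambda\cU)$, we obtain \eqref{eq:coercive}.

Next multiply \eqref{eq:V} by $\overline{\Lambda V}$ and take real parts. The drift term drops out, and
\begin{align*}
\Re\int_{B_r}\Delta V\,\overline{\Lambda V}&=r\int_{\partial B_r}\Big(|\partial_rV|^2-\frac12|\nabla V|^2\Big)+\Big(\frac n2+s\Big)\cX-(1+s)\cD,\\
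\Re\int_{B_r}N(V)\overline{\Lambda V}&=\frac rq\cU'+c_2\cU .
\end{align*}
The first term on the right of the first line is at most $\frac r2\cD'$. This gives \eqref{eq:mono}.
\end{proof}

The datum enters only through the behavior of $\cD$ at infinity.

\begin{lemma}\label{lem:infinity}
There is a constant $C_*$, depending only on $n$, such that
\[
\limsup_{r\to\infty}r^{-2-2s}\big(\cD(r)+|\cF(r)|\big)\le C_*A^2 .
\]
\end{lemma}

\begin{proof}
Since $s>0$, Lemma \ref{lem:linear} and \eqref{eq:res2} give $|P|\le\chi|\varphi_s|+f$ for some $f\in L^2$. Test \eqref{eq:P} with $\xi\overline P$, where $\xi\in C_c^\infty(B_{2r})$ is a standard cut-off for $B_r$, and take real parts. For $r\ge1$ we find
\[
\cD(r)\le C\int_{B_{2r}}\langle y\rangle^2|P|^2+2\|P\|_q^q\le CA^2r^{2+2s}+Cr^2\|f\|_2^2+2\|P\|_q^q .
\]
Also $\cU\le\|P\|_q^q$. Divide by $r^{2+2s}$ and let $r\to\infty$.
\end{proof}

To bound $\|P\|_q$, it suffices to show that $\cU$ grows sublinearly.

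\begin{lemma}\label{lem:closing}
Suppose that $\cU(r)\le Kr^m$ for all $r\ge1$, where $0\le m<1$. Then $\|P\|_q\le2\|P_0\|_q+C(K,m)$.
\end{lemma}

\begin{proof}
On the annulus $\{2^j\le|y|<2^{j+1}\}$, the $L^{q'}$ norm of $N(P)$ is at most $\cU(2^{j+1})^\kappa\|P\|_q$. So \eqref{eq:fixed} and \eqref{eq:res1} give, for $j_0\ge1$,
\[
\|P\|_q\le\|P_0\|_q+C\,\cU(2^{j_0})^{1/q'}+CK^\kappa\|P\|_q\sum_{j\ge j_0}j\,2^{-j\kappa(1-m)}.
\]
For large $j_0=j_0(K,m)$, the last term is at most $\frac12\|P\|_q$.
\end{proof}

\subsection{The case $0\le s_c<\frac12$}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Put $\eta=\frac12-s_c$ if $s_c>0$, and $\eta=\frac14$ if $s_c=0$. In both cases $2s-1\le-2\eta$. Define
\[
k(\rho)=\sup_{r\ge\rho}r^{-2-2s}\cD(r).
\]
In Steps 1 and 2 we assume that $k(\rho)\le K$ and that $\rho\ge\rho_0(K)$ is large.

\textbf{Step 1: The nonlinear term.} Let $R=|y_0|\ge\rho$. We apply Proposition \ref{prop:eps} to the whole ball $\cB$, so that $L=R^2/2$. By \eqref{eq:dict} and \eqref{eq:control},
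\[
\theta\le CKR^{2s_c+2s-2},\qquad L^{\frac12-s_c}\theta\le CKR^{2s-1}\le R^{-\eta}.
\]
With $\epsilon=\eta\alpha/4$, the proposition and \eqref{eq:dict} give
\[
\int_{B_{R/16}(y_0)}|P|^q\le CKR^{2s-\eta\alpha/4}.
\]
A bounded number of such balls covers a dyadic annulus. Therefore
\begin{equation}\label{eq:annulus}
\cU(2r)-\cU(r)\le CKr^{2s-\eta\alpha/4},\qquad r\ge\rho .
\end{equation}

\textbf{Step 2: Improvement of the bound.} Insert $\cD'=(\cF'-\lambda c_2\cU')/(1+s)$ into the first term on the right of \eqref{eq:mono}. Using \eqref{eq:control} for $\cX$, we get
\[
\big(r^{-2-2s}\cF\big)'\ge-Cr^{-2-2s}\cU'-Cr^{-4-2s}\cD'.
\]
Integrate from $r\ge\rho$ to infinity, summing over dyadic intervals. Lemma \ref{lem:infinity}, \eqref{eq:annulus} and $k(\rho)\le K$ yield
\[
r^{-2-2s}\cF(r)\le C_*A^2+CKr^{-2}.
\]
For $r\le r'\le2r$, \eqref{eq:coercive} and \eqref{eq:control} give $c_1\cD(r)\le\cF(r')+4c_2\cD'(r')/r'$. Averaging over $r'$, we conclude that
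\begin{equation}\label{eq:improve}
k(\rho)\le C_0A^2+CK\rho^{-2}\le C_0A^2+1 .
\end{equation}
Here $C_0\ge C_*$ depends only on $n$ and $\alpha$.

\textbf{Step 3: Induction from infinity.} Fix $K=8(C_0A^2+1)$ and $\rho_0=\rho_0(K)$. By Lemma \ref{lem:infinity}, $k(2^j\rho_0)\le K$ for all large $j$. Since $\cD$ is nondecreasing, $k(\rho/2)\le8k(\rho)$. Hence \eqref{eq:improve} shows that $k(2^j\rho_0)\le K$ implies $k(2^{j-1}\rho_0)\le K$ for $j\ge1$. It follows that $k(\rho_0)\le K$.

Together with \eqref{eq:control}, this proves the first bound in \eqref{eq:apriori1}. It also bounds $P$ in $H^1(B_{\rho_0})$, by the Poincar\'e inequality, so $\cU(\rho_0)\le C(A)$. Summing \eqref{eq:annulus} gives the second bound in \eqref{eq:apriori1}. When $s_c=0$ the sum converges uniformly in $s$, because $2s-\eta\alpha/4\le-\alpha/32$. Finally, Lemma \ref{lem:closing} with $m=2s_c$ gives \eqref{eq:apriori2}.
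\end{proof}

\subsection{The defocusing cubic equation in three dimensions}

\begin{proof}[Proof of Theorem \ref{thm:apriori3}]
Constants in this proof may depend on $A$. Put $W=P-P_0=-G_{1/4}N(P)$, which belongs to $L^2\cap L^4$.

\textbf{Step 1: Local bounds.} Since $\lambda=1$, \eqref{eq:mono} and \eqref{eq:control} give
\[
\cF\le\Big(\frac r2+\frac8r\Big)\cD'\le\frac{r^2+16}{3r}\cF'.
\]
Thus $(r^2+16)^{-3/2}\cF$ is nondecreasing. By Lemma \ref{lem:infinity},
\begin{equation}\label{eq:cubiclocal}
\cD(r)+\cU(r)\le Cr^3,\qquad r\ge1 .
\end{equation}

Let $R=|y_0|$ be large and $L=R^2/2$, and use the notation of Section \ref{sec:local}. Write $\psi=\psi_0+w$ according to $P=P_0+W$. Then $|\psi_0|\le CR^{-2}$ on $\cB$. By \eqref{eq:dict}, \eqref{eq:control} and \eqref{eq:cubiclocal}, we have $\int_\cB e\le CL$.

Here $b=\frac12$, so \eqref{eq:rellich} implies $E+\frac12U\le(r+C_1)E'+C_1rR^{-2}E$ for some absolute constant $C_1$. Consequently
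\[
\frac d{dr}\,\frac{\exp(C_1r/R^2)E}{r+C_1}\ge\frac U{2(r+C_1)^2}.
\]
For $|z|\le L/2$ and $1\le r\le L/2$, it follows that
\begin{equation}\label{eq:cubicmono}
E(z,1)\le\frac{CE(z,r)}r\le C,\qquad\int_1^{L/2}\frac{U(z,\rho)}{\rho^2}\,d\rho\le C .
\end{equation}
Moreover, \eqref{eq:helm} gives $\Delta|\psi|^2\ge2|\nabla\psi|^2-|\psi|^2$. The mean value inequality and a cut-off argument yield
\begin{equation}\label{eq:subsol}
|\psi(z)|^2\le CE(z,1),\qquad E(z,r)\le C\int_{B_{2r}(z)}|w|^2+CR^{-4}r^3
\end{equation}
for $|z|\le L/2$ and $1\le r\le L/4$. In particular $|\psi|+|w|\le C$ on $B_{L/2}$.

\textbf{Step 2: A logarithmic gain.} Let $\epsilon\in(0,1)$, $R\ge R_1(\epsilon,A)$, and
\[
\Sigma=\{z\in B_{L/4}:|\psi(z)|>\epsilon\}.
\]
By the second bound in \eqref{eq:cubicmono}, for each $z\in\Sigma$ there is $r_z\in[1,R]$ with $U(z,10r_z)\le Cr_z/\log R$. On the other hand, \eqref{eq:cubicmono} and \eqref{eq:subsol} give
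\[
\epsilon^2r_z\le CE(z,r_z)\le C\int_{B_{2r_z}(z)}|w|^2+CR^{-2}r_z .
\]
The last term can be absorbed into the left side. By the Vitali lemma, there are disjoint balls $B_{2r_i}(z_i)$, $r_i=r_{z_i}$, such that the balls $B_{10r_i}(z_i)$ cover $\Sigma$. Hence
\[
\epsilon^4|\Sigma|\le\sum_iU(z_i,10r_i)\le\frac C{\epsilon^2\log R}\int_\cB|w|^2 .
\]
We have $|w|\le2\epsilon$ on $B_{L/4}\setminus\Sigma$ and $|w|\le C$ on $\Sigma$. For large $R_1$ we obtain $\int_{B_{L/4}}|w|^3\le3\epsilon\int_\cB|w|^2$, that is,
\[
\frac1R\int_{B_{R/8}(y_0)}|W|^3\le3\epsilon\int_{B_{R/2}(y_0)}|W|^2 .
\]
Cover each dyadic annulus by a bounded number of such balls. This gives
\begin{equation}\label{eq:gain}
\int_{|y|\ge R_1}\frac{|W|^3}{|y|}\le C\epsilon\|W\|_2^2 .
\end{equation}

\textbf{Step 3: The mass of the remainder.} We apply \eqref{eq:res2} with $F=N(P)$. The term $|P|^2|W|^2$ is real and cancels, so
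\[
\frac14\|W\|_2^2=-\Im\int|P|^2\,W\overline{P_0}\le2\int\big(|P_0|^3|W|+|P_0||W|^3\big).
\]
Now $\|P_0\|_6\le C$. We use \eqref{eq:cubiclocal} in $B_{R_1}$ and \eqref{eq:gain} outside it, and find
\[
\|W\|_2^2\le C\|W\|_2+C(R_1)+C\epsilon\|W\|_2^2 .
\]
Choosing $\epsilon$ small gives $\|W\|_2\le C$.

\textbf{Step 4: The $L^4$ bound.} In the rescaled variables we now have $\int_\cB|w|^2\le CR$. Let $\rho=R^{3/2}$. Cover $B_{L/4}$ by at most $CR^{3/2}$ balls $B_{\rho/8}(z_i)$ with $z_i\in B_{L/4}$, in such a way that the balls $B_{2\rho}(z_i)$ have bounded overlap. By \eqref{eq:subsol},
\[
\theta_i:=\frac{E(z_i,\rho)}\rho\le CR^{-3/2}\int_{B_{2\rho}(z_i)}|w|^2+CR^{-1}.
\]
Thus $\theta_i\le CR^{-1/2}$ and $\sum_i\theta_i^2\le CR^{-1/2}$. Proposition \ref{prop:eps}, with $\eta=\epsilon=\frac14$, gives
\[
\int_{B_{L/4}}|\psi|^4\le R^{1/4}\sum_i\theta_i^2\le CR^{-1/4}.
\]
By \eqref{eq:dict}, this says that $\int_{B_{R/8}(y_0)}|P|^4\le CR^{3/4}$ for large $R$. Together with \eqref{eq:cubiclocal}, we obtain $\cU(r)\le Cr^{3/4}$ for $r\ge1$. Since $\|P_0\|_4\le C$, Lemma \ref{lem:closing} completes the proof.
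\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cubic}]
\textbf{Step 1: Smooth data.} Let $a$ be smooth, and let the parameters be as in Theorem \ref{thm:apriori} or Theorem \ref{thm:apriori3}. In all cases $s<n\kappa/2$, so $P_0\in L^q$ by Lemma \ref{lem:linear}. The same lemma provides the pointwise bound assumed in Theorem \ref{thm:apriori3}.

Regard $L^q$ as a real Banach space, and set
\[
\Psi(P)=P+\lambda G_{s/2}N(P).
\]
The map $N:L^q\to L^{q'}$ is continuous and bounded on bounded sets. By Lemma \ref{lem:resolvent}, $\Psi$ is therefore a compact perturbation of the identity. For $\sigma\in[0,1]$, the equation $\Psi(P)=\sigma P_0$ is \eqref{eq:fixed} with $\sigma a$ in place of $a$. By the a priori estimates, all its solutions lie in a fixed open ball $\mathcal O\subset L^q$ centered at zero.

Borsuk's theorem \cite[Section 8]{De} states that an odd compact perturbation of the identity with no zero on $\partial\mathcal O$ has odd Leray-Schauder degree. Since $\Psi$ is odd, homotopy invariance gives
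\[
\deg(\Psi,\mathcal O,P_0)=\deg(\Psi,\mathcal O,0)\ne0 .
\]
Hence \eqref{eq:fixed} has a solution.

In the setting of Theorem \ref{thm:cubic}, the function $u(t)=t^{1/4}S_tP$ is smooth and satisfies \eqref{eq:duhamel}. Scaling and Theorem \ref{thm:apriori3} give the two stated bounds, and the second of them implies $u(t)\to\varphi$ in $\mathcal S'$. This proves Theorem \ref{thm:cubic}.

\textbf{Step 2: Approximation.} Let $0\le s_c<\frac12$ and $a\in L^2(S^{n-1})$. Let $a_k$ be the averages of the rotations of $a$ against a smooth nonnegative approximate identity on $SO(n)$. Then $a_k$ is smooth, $\|a_k\|_{L^2}\le A$, and $a_k\to a$ in $L^2$. Put $s_k=s_c$ if $s_c>0$, and $s_k=\alpha/(64k)$ if $s_c=0$. The functions $\varphi^{(k)}=|x|^{s_k-n/2}a_k(x/|x|)$ converge to $\varphi$ in $\mathcal S'$.

Let $P^{(k)}$ be a solution given by Step 1 for $(a_k,s_k)$. By \eqref{eq:apriori1}, a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^q_{\rm loc}$ to a solution $P$ of \eqref{eq:P} with $s=s_c$. The polynomial bounds in \eqref{eq:apriori1} also give convergence in $\mathcal S'$. Thus $Q=e^{i|y|^2/8}P$ is of class $C^2$ and satisfies \eqref{eq:mainbounds}, and the corresponding function $u$ solves the equation for $t>0$.

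\textbf{Step 3: The Duhamel formula.} In case (ii), the sequence $P^{(k)}$ is bounded in $L^q$ by \eqref{eq:apriori1}. In case (iii), rotation invariance gives $\|e^{i\Delta}\varphi^{(k)}\|_q\le\|e^{i\Delta}\varphi\|_q$, so the sequence is bounded by \eqref{eq:apriori2}. In both cases $N(P^{(k)})\rightharpoonup N(P)$ weakly in $L^{q'}$, and $G_{s_k/2}\to G_{s_c/2}$ in norm. We may therefore pass to the limit in \eqref{eq:fixed} in the sense of distributions. This proves \eqref{eq:duhamel} and the stated $L^q$ bounds. The integral converges absolutely by \eqref{eq:disp}. The $L^2$ bound in (iii) follows from \eqref{eq:res2} and scaling.

\textbf{Step 4: The initial condition.} Let $\tilde u$ be any function of the form \eqref{eq:ss} that satisfies \eqref{eq:mainbounds} and \eqref{eq:duhamel}, with datum $\tilde\varphi$. For $t\le1\le\rho$, scaling gives
\[
\int_{B_\rho}|\tilde u(t)|^q\,dx\le C(A)t^{s_c-1}(\rho/\sqrt t)^{2s_c}=C(A)t^{-1}\rho^{2s_c}.
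\]
Hence $\|\langle x\rangle^{-2}N(\tilde u(t))\|_{q'}\le C(A)t^{-1/q'}$. For $\zeta\in\mathcal S$, the functions $e^{-it\Delta}\zeta$, $0\le t\le1$, form a bounded subset of $\mathcal S$. So \eqref{eq:duhamel} yields
\begin{equation}\label{eq:initial}
|\langle\tilde u(t)-e^{it\Delta}\tilde\varphi,\zeta\rangle|\le C(A,\zeta)t^{1/q},\qquad0<t\le1 .
\end{equation}
If $s_c=0$, this applies to $u$ itself, by Step 3. If $s_c>0$, it applies to the approximating solutions, and \eqref{eq:initial} passes to the limit for each fixed $t$. In either case $u(t)\to\varphi$ in $\mathcal S'$. This proves Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:linear}}\label{app}

Write $\varphi_s=f+g$ with $f=\chi\varphi_s$. All derivatives of $\Delta f$ are $O(\langle x\rangle^{s-n/2-2})$, and hence $O(\langle x\rangle^{-n/2-s})$. For any positive integer $M$,
\[
e^{i\Delta}f-f=i\int_0^1e^{it\Delta}(1-\Delta)^{-M}\big[(1-\Delta)^M\Delta f\big]\,dt .
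\]
If $2M>3n+2$, the derivatives of the symbol $e^{-it|\xi|^2}\langle\xi\rangle^{-2M}$ up to order $2n+2$ are integrable, uniformly for $0\le t\le1$. The kernel of $e^{it\Delta}(1-\Delta)^{-M}$ is then $O(\langle x\rangle^{-2n-2})$. It follows that $|e^{i\Delta}f-f|\le C\langle y\rangle^{-n/2-s}$.

For the other part, $|e^{i\Delta}g(y)|=C|\widehat h(y/2)|$, where $h=e^{i|x|^2/4}g$. The function $h$ is supported in $\overline{B_2}$ and satisfies $|\nabla^mh|\le C_m|x|^{s-n/2-m}$ for all $m$. Split it smoothly into pieces $h_j$ supported where $|x|\sim2^{-j}$, $j\ge0$. Integration by parts gives
\[
|\widehat{h_j}(y)|\le C2^{-j(n/2+s)}(1+2^{-j}|y|)^{-n-1}.
\]
The sum over $j$ is at most $C\langle y\rangle^{-n/2-s}$, which proves the main estimate of the lemma. Finally, $\langle y\rangle^{s-n/2}\in L^q$ exactly when $s<n\kappa/2$. \qed

\begin{thebibliography}{99}

\bibitem{AGKR} D. Albritton, J. Guillod, M. Korobkov and X. Ren, \emph{Forward self-similar solutions to the 2D Navier--Stokes equations}, arXiv:2601.03161.

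\bibitem{BMR} Y. Bahri, Y. Martel and P. Rapha\"el, \emph{Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations}, Ann. Henri Poincar\'e 22 (2021), 1701--1749.

\bibitem{Ca} R. Carles, \emph{Nonlinear Schr\"odinger equations with repulsive harmonic potential and applications}, SIAM J. Math. Anal. 35 (2003), 823--843.

\bibitem{CVV} T. Cazenave, L. Vega and M. C. Vilela, \emph{A note on the nonlinear Schr\"odinger equation in weak $L^p$ spaces}, Commun. Contemp. Math. 3 (2001), 153--162.

\bibitem{CW1} T. Cazenave and F. B. Weissler, \emph{Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations}, Math. Z. 228 (1998), 83--120.

\bibitem{CW2} T. Cazenave and F. B. Weissler, \emph{More self-similar solutions of the nonlinear Schr\"odinger equation}, NoDEA 5 (1998), 355--365.

\bibitem{CEW} H. Chen, G. Ev\'equoz and T. Weth, \emph{Complex solutions and stationary scattering for the nonlinear Helmholtz equation}, SIAM J. Math. Anal. 53 (2021), 2349--2372.

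\bibitem{Ch} H. Choi, \emph{Self-similar solutions of the two-dimensional incompressible Euler equation from large initial data}, arXiv:2607.19700.

\bibitem{De} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. 165 (2016), 3435--3516.

\bibitem{DS} R. Donninger and B. Sch\"orkhuber, \emph{Self-similar blowup for the cubic Schr\"odinger equation}, preprint, 2024.

\bibitem{Gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem{GLX} C. Gui, H. Liu and C. Xie, \emph{On the forward self-similar solutions to the two-dimensional Navier-Stokes equations}, arXiv:2601.03833.

\bibitem{GLX2} C. Gui, H. Liu and C. Xie, \emph{Large forward discretely self-similar solutions to the two-dimensional Navier-Stokes equations with rough data}, arXiv:2609.28157.

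\bibitem{HS} T. Y. Hou and P. Song, \emph{Forward self-similar solutions to the 2D hypodissipative Navier-Stokes equations}, arXiv:2603.12497.

\bibitem{JS} H. Jia and V. \v{S}ver\'ak, \emph{Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions}, Invent. Math. 196 (2014), 233--265.

\bibitem{KW} O. Kavian and F. B. Weissler, \emph{Self-similar solutions of the pseudo-conformally invariant nonlinear Schr\"odinger equation}, Michigan Math. J. 41 (1994), 151--173.

\bibitem{KRS} C. E. Kenig, A. Ruiz and C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.

\bibitem{KT} H. Koch and D. Tataru, \emph{$L^p$ eigenfunction bounds for the Hermite operator}, Duke Math. J. 128 (2005), 369--392.

\bibitem{ML} C. S. Morawetz and D. Ludwig, \emph{An inequality for the reduced wave operator and the justification of geometrical optics}, Comm. Pure Appl. Math. 21 (1968), 187--203.

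\bibitem{PV} B. Perthame and L. Vega, \emph{Morrey-Campanato estimates for Helmholtz equations}, J. Funct. Anal. 164 (1999), 340--355.

\bibitem{Pl} F. Planchon, \emph{On the Cauchy problem in Besov spaces for a non-linear Schr\"odinger equation}, Commun. Contemp. Math. 2 (2000), 243--254.

\bibitem{RY} F. Ribaud and A. Youssfi, \emph{Regular and self-similar solutions of nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 77 (1998), 1065--1079.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{ZPKC} X. Zheng, D. Pilarczyk, G. Karch and M. Cannone, \emph{Large self-similar solutions of a convection--diffusion equation}, arXiv:2610.07259.

\end{thebibliography}

\end{document}
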